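# The one-loop coefficient in the surface tension of Φ⁴₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low temperature asymptotics of the surface tension of the renormalised $\Phi^4_3$ model up to and including the term of order one, uniformly in the volume and the lattice spacing. That term is given by a Carleman–Fredholm determinant per unit area and equals $-\frac{3}{32\pi}(4-\log 3)$, as one-loop perturbation theory predicts. The proof joins Gaussian analysis to reflection positivity and stochastic control. Along the way, we show that the infrared bound gives the optimal drift much better integrability than its finite energy alone.

## 1 Introduction

In [Klo22], Klose computed the constant coefficient in the Laplace asymptotics of a singular stochastic PDE. The second chaos component of the renormalised Hessian contributes the Carleman–Fredholm determinant $\det_2$ of the classical Hessian, and renormalisation only affects the mean. We apply this principle to an interface in $\Phi^4_3$, where the volume tends to infinity at a fixed value of the small parameter.

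Let $a\le1\le L$ be powers of two and $\Lambda=a\mathbb Z^3\cap[0,L)^3$. Let $\Omega^\pm$ be the space of fields on $a\mathbb Z^3$ that are $L$-periodic in $x_2,x_3$ and satisfy $\phi(x+Le_1)=\pm\phi(x)$. We write $\int f=a^3\sum_\Lambda f$, and $\nabla,\Delta$ are the lattice derivatives. With $U(y)=\frac18(y^2-1)^2$, set
$$S(\phi)=\int\tfrac12|\nabla\phi|^2+U(\phi),\qquad H(\phi)=\varepsilon^{-2}S(\phi)-\tfrac34(c_1-\varepsilon^2c_2)\int\phi^2 .$$
Here $c_1=\mathsf C(0)$ and $c_2=a^3\sum_x\mathsf C(x)^3$, where $\mathsf C$ is the Green's function of $A=1-\Delta$ on $a\mathbb Z^3$. These are the usual divergent counterterms [BFS83]. Antiperiodicity forces an interface, and the *surface tension* is
$$\tau_{a,L}(\varepsilon)=-\frac1{L^2}\log\frac{\mathcal Z^-}{\mathcal Z^+},\qquad \mathcal Z^\pm=\int_{\Omega^\pm}e^{-H(\phi)}\,d\phi .$$
The classical wall $k(x_1)=\tanh(x_1/2)$ has energy $\frac23$ per unit area. Its Hessian is $1-\Delta+V$, where $V=U''(k)-1=-\frac32\operatorname{sech}^2(x_1/2)$.

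**Main result.**

**Theorem 1.** *There are $\alpha,\varepsilon_0,C>0$ and, for each $\varepsilon\le\varepsilon_0$, a number $a_0(\varepsilon)>0$ such that, for all dyadic $a\le a_0(\varepsilon)$ and $L\ge1/\varepsilon$,*
$$\Big|\tau_{a,L}(\varepsilon)-\frac{2}{3\varepsilon^2}-\tau_1\Big|\le C\varepsilon^\alpha,$$
*where*
$$\tau_1=\frac12\int_{\mathbb R^2}\log\det{}_2\Big(1+V\,(1+|\mathbf p|^2-\partial_1^2)^{-1}\Big)\frac{d\mathbf p}{(2\pi)^2}=-\frac3{32\pi}(4-\log3).\tag{1.1}$$

**Remark 1.1.** The estimate applies to every limit point as $a\to0$ and $L\to\infty$, in either order. We do not prove that the limit is unique. Our $\alpha$ is very small, whereas perturbation theory suggests $\alpha=2$.

**Previous work.** The one-loop mass of the two-dimensional kink was computed by Dashen, Hasslacher and Neveu [DHN74]. The three-dimensional analogue was studied by Brézin and Feng [BF84] and by Münster [Mün90]. For the value (1.1) in the present renormalisation scheme, see [RNW02, OEZG24]. These calculations are perturbative. The closest rigorous results are the following.

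- In two dimensions, Bellissard, Fröhlich and Gidas [BFG78] bounded the soliton mass by means of a surface tension. Stuart [Stu19] derived the mass shift of [DHN74] for the dynamics with a spatial cut-off.
- In three dimensions, Fröhlich, Simon and Spencer [FSS76] proved that a phase transition occurs. Chandra, Gunaratnam and Weber [CGW22] proved a surface order large deviation upper bound, without identifying the rate.
- On a fixed two-dimensional torus, Carleman–Fredholm prefactors appear in [BDW17, Klo22, GST24].

We know of no earlier proof of Theorem 1.

**Our contribution.** Three things prevent a direct use of Laplace's method. The bulk free energies are of order $L^3$ and must cancel. The Hessian of an infinite wall has no spectral gap. Finally, the $\Phi^4_3$ measure is singular with respect to the free field.

In [Klo22], first-order optimality improves the regularity of the minimiser, and this makes the singular products tractable. Our counterpart is Proposition 2.3, in which optimality and the infrared bound give all moments of the optimal drift. This removes the large field problem and leads to Theorem 3.2, which eliminates the small scales at the price of a small and *strictly local* error.

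The change of drift in Section 3 is adapted from Barashkov and Gubinelli [BG20]. Lemma 2.1 follows the polynomial method of Bauerschmidt [Bau13], with finite range square roots as in Schweiger [Sch22]. The use of chessboard estimates [FILS78] in a Peierls argument for $\Phi^4_3$ follows [CGW22].

**Structure of the article.** Section 2 treats the optimal drift, Section 3 the small scales, and Section 4 the determinant. Sections 5 and 6 prove the two bounds in Theorem 1. Appendix A contains deterministic constructions, and Appendix B states the inequalities we quote.

**Notational conventions.** We fix a sufficiently large absolute integer $K$. Let $\ell$ be the power of two with $\ell^{100K}\le1/\varepsilon<(2\ell)^{100K}$. Throughout, $\varepsilon$ is small. Constants in $\lesssim$ and $O(\cdot)$, as well as $c$ and $C$, may depend on $K$ and on a moment exponent $p$, but never on $\varepsilon,a,L$. Exponents written $O(1)$ do not depend on $K$. We set $\mathcal A(f)=\frac12\langle f,Af\rangle$ and $\|f\|_{H^{-1}}^2=\langle f,A^{-1}f\rangle$. Relative entropy is denoted by $\operatorname{Ent}(\cdot|\cdot)$.

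**Glossary.**

| Object | Meaning |
|---|---|
| $\nu$ | The probability measure $e^{-H}d\phi/\mathcal Z^+$ on $\Omega^+$ |
| $\mu^\pm$, or $\mu$ | The Gaussian measure on $\Omega^\pm$ with covariance $A^{-1}$ |
| $\mathfrak m$ | The magnetisation $L^{-3}\int\phi$ |
| $\overline{\mathbb E}f$ | $L^{-3}\,\mathbb E\int f$ |
| $M$ | The frequency cut-off $\ell^K$, so that $\varepsilon\asymp M^{-100}$ |
| $\lambda,\ \rho,\ \delta,\ w$ | $1-\ell^{-8},\ \ell^{-8},\ \ell^{-31},\ \ell^{3}\delta^{-4}$ |
| $\tau_*$ | $\frac2{3\varepsilon^2}+\tau_1$ |

## 2 Improved integrability of the optimal drift

Sections 2 and 3 hold for all dyadic $a\le1$ and $L\ge16$.

### 2.1 Backgrounds and scales

A *background* is a field $\kappa\in\Omega^\pm$ with $|\kappa|\le1$, $|\nabla\kappa|\le1$ and $|\Delta\kappa-U'(\kappa)|\le\varepsilon^2$. Let $v=U''(\kappa)-1$, let $\mathrm{He}_i(y;c)$ be the Hermite polynomials with variance $c$, and set
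$$P_c(y)=\frac{U'(\kappa)-\Delta\kappa}{\varepsilon}\,y+\frac v2\mathrm{He}_2(y;c)+\frac{\varepsilon\kappa}2\mathrm{He}_3(y;c)+\frac{\varepsilon^2}8\mathrm{He}_4(y;c).$$
With $\phi=\kappa+\varepsilon\eta$, Taylor expansion gives
$$H(\phi)=\varepsilon^{-2}S(\kappa)+\mathcal A(\eta)+\mathcal V(\eta)+c_0L^3,\qquad \mathcal V(\eta)=\int P_{c_1}(\eta)+\tfrac34\varepsilon^2c_2(\kappa+\varepsilon\eta)^2,\tag{2.1}$$
where $c_0$ depends only on $\varepsilon$ and $a$. The next lemma is proved in Appendix A.

**Lemma 2.1.** *There are $J\ge0$ and convolution operators $R,q_0,\dots,q_{J-1}$, with $q_j$ mapping $\mathbb R^{16}$-valued fields to scalar ones, such that*
$$A^{-1}=R^2A^{-1}+\sum_j\Gamma_j,\qquad\Gamma_j=q_jq_j^*.$$
*With $t_j=2^{j+1}M\le1/a$, the ranges of $R$ and $q_j$ are $O(1/M)$ and $O(1/t_j)$. Moreover $0\le\hat R\le1$, $\hat R(0)\ge\frac12$, and*
$$\hat R(\mathbf p)\lesssim(1+|\mathbf p|/M)^{-4},\qquad\hat\Gamma_j(\mathbf p)\lesssim t_j^{-2}(1+|\mathbf p|/t_j)^{-10}.$$

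For $s\in[j,j+1)$ we write $q,\Gamma,t$ for $q_j,\Gamma_j,t_j$, and set $\varsigma_s=(j+1-s)^{-1/2}$ and $G_s=\int_0^s\Gamma$. Plancherel's identity and the finite range give
$$\|R\|_{L^1}+M^{-1}\|\nabla R\|_{L^1}+t\|q\|_{L^1}+\|\nabla q\|_{L^1}\lesssim1,\qquad|\Gamma|\lesssim t.$$
Summing over scales gives
$$|G_s(x)|\lesssim\min(t,|x|^{-1}),\qquad\hat G_s(\mathbf p)\lesssim\min(M^{-2},|\mathbf p|^{-2}).$$
Finally, let $c_M=c_1-G_J(0)=(R^2\mathsf C)(0)\lesssim M$ and $P=P_{c_M}$.

### 2.2 The control problem

A *control* is a triple $(\psi,\beta,u)$ on a filtered probability space, where

- $\psi\in\Omega^\pm$ is $\mathcal F_0$-measurable with $\operatorname{Ent}(\psi|\mu)<\infty$;
- $\beta$ is a standard Brownian motion in $(\Omega^\pm)^{16}$ for the $L^2$ inner product;
- $u$ is progressively measurable and square integrable.

We set
$$\xi=R\psi,\qquad W_s=\int_0^sq\,d\beta,\qquad Z_s=\int_0^sq\,u,\qquad\eta=\xi+W_J+Z_J,$$
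$$\mathcal J=\operatorname{Ent}(\psi|\mu)+\mathbb E\Big[\mathcal V(\eta)+\frac12\int_0^J\|u_s\|_{L^2}^2ds\Big].$$
By (B4) and the Gibbs variational principle,
$$-\log\int e^{-\mathcal V}d\mu\le\mathcal J.\tag{2.2}$$

Conversely, let $E\subset\Omega^+$ have positive measure. Under $\mathbb P_0$, let $\psi\sim\mu$ and a Brownian motion $X$ be independent. Then $\eta=R\psi+\int q\,dX$ has law $\mu$. Define $\mathbb P\propto\mathbf 1_E(\phi)e^{-\mathcal V(\eta)}\mathbb P_0$, so that $\phi$ has law $\nu(\cdot|E)$ under $\mathbb P$. By (B4), we have $X=\beta+\int u$ for a control that satisfies
$$-\log\int\mathbf 1_E\,e^{-\mathcal V}d\mu=\mathcal J.\tag{2.3}$$
We call it the *optimal control* for $E$.

### 2.3 Using optimality

**Definition 2.2.** The event $E$ is *tame* if, for all $p<\infty$ and all $g$ supported in a ball of radius $2$,
$$\|\langle\phi,g\rangle\|_{L^p(\nu(\cdot|E))}\lesssim M^{1/10}\|g\|_{H^{-1}}.$$
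A control is *tame* if, for all $p,x,s$,
$$\|\varepsilon\xi(x)\|_{L^p(\mathbb P)}+\|\varepsilon\nabla\xi(x)\|_{L^p(\mathbb P)}\lesssim M^2,\qquad\|\varepsilon\dot Z_s(x)\|_{L^p(\mathbb P)}\lesssim M^{1/10}t^{1/2}\varsigma_s.\tag{2.4}$$

**Proposition 2.3.** *The optimal control for a tame event is tame. For $f$ supported in a unit ball, it satisfies*
$$\|\varepsilon\langle u_s,f\rangle\|_{L^p(\mathbb P)}\lesssim M^{1/10}\varsigma_s\|f\|_{L^2},\qquad\|\varepsilon\langle\eta-\xi,f\rangle\|_{L^p(\mathbb P)}\lesssim M^{1/10}\langle f,G_Jf\rangle^{1/2}.\tag{2.5}$$

*Proof.* Let $\Phi$ be a linear functional of $(\psi,X)$ with $\mathbb P_0$-variance $\sigma^2$. The conditional law of $(\psi,X)$ given $\eta$ is the same under $\mathbb P$ and $\mathbb P_0$. Hence
$$\Phi=\langle\eta,g\rangle+\Phi',\qquad g=A\,\mathbb E_0[\Phi\eta],\qquad\|g\|_{H^{-1}}\le\sigma,\tag{2.6}$$
where $\Phi'$ is centred Gaussian under $\mathbb P$ with variance at most $\sigma^2$. If $g$ is supported in a ball of radius $2$, we get $\|\varepsilon\Phi\|_{L^p(\mathbb P)}\lesssim M^{1/10}\sigma$.

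This applies to $\xi(x)$, for which $g=R^2\delta_x$ and $\sigma^2\lesssim M$. It applies to $\nabla\xi(x)$, for which $\sigma^2\lesssim M^3$. It also applies to $\langle\eta-\xi,f\rangle$, for which $g=AG_Jf$.

The density of $\mathbb P$ depends on $X$ only through its values at integer times. Given these values and $\psi$, the process $X$ therefore consists of Brownian bridges. Projecting their drift onto $\mathcal F_s$ gives the optimality condition
$$u_s=\mathbb E\Big[\frac{X_{j+1}-X_s}{j+1-s}\,\Big|\,\mathcal F_s\Big].$$
Tested against $f$, the quotient has $\sigma=\varsigma_s\|f\|_{L^2}$ and $g=Aqf$. Jensen's inequality gives the first bound in (2.5). Taking for $f$ the kernel of $q$ gives the bound on $\dot Z$. ∎

## 3 Removing the small scales

For a random field $f$, let $\|f\|_p$ be either the *mean norm* $(\overline{\mathbb E}|f|^p)^{1/p}$ or the *maximum norm* $\max_x\|f(x)\|_{L^p(\mathbb P)}$. Both are translation invariant and satisfy Hölder's inequality. Sections 3.1 and 3.2 hold for either choice.

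### 3.1 Wiener chaos estimates

Let $W^{:i:}=\mathrm{He}_i(W_s;G_s(0))$ and $\gamma=\int\Gamma G_s^2=O(1)$. Define
$$\Xi_1=W\,\Gamma W^{:3:},\qquad\Xi_2=W^{:2:}\,\Gamma W^{:2:}-2\gamma,\qquad\Xi_3=W^{:2:}\,\Gamma W^{:3:}-6\gamma W.$$
Let $\varrho$ be the uniform probability density on the lattice points of $[-t^{-3/5},t^{-3/5}]^3$.

**Lemma 3.1.** *We have $\|\Xi_1\|_p+\|\Xi_2\|_p\lesssim1$, $\|\Xi_3\|_p\lesssim t^{1/2}$, and $\|\varrho*\Xi_i\|_2\lesssim t^{-1/20}$ for $i=1,2,3$.*

*Proof.* The first two bounds follow from $\|W^{:i:}\|_p\le C(pt)^{i/2}$ and $\|\Gamma\|_{L^1}\lesssim t^{-2}$.

By Wick's formula, the component of $W^{:i:}\Gamma W^{:i':}$ in the chaos of order $d=i+i'-2m$ is a multiple of
$$\int\Gamma(y)G_s(y)^m:\!W(x)^{i-m}W(x+y)^{i'-m}\!:dy.$$
Its covariance at separation $x$ is $O(t^{2m-4}\min(t,|x|^{-1})^d)$ and vanishes for $|x|>1$. In each case with $d\ge2$, the integral of this bound is $O(t^{-2}\log t)$.

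The component with $d=0$ has been subtracted. The first chaos component of $\Xi_3$ is $6\int\Gamma G_s^2(y)\,(W(x+y)-W(x))\,dy$. Its spectral density is $O(t^{-2}|\mathbf p|^2\hat G_s)=O(t^{-2})$. Altogether,
$$\|\varrho*\Xi_i\|_2^2\lesssim\|\varrho\|^2_{L^2}\,t^{-2}\log t\lesssim t^{-1/5}\log t.\qquad∎$$

### 3.2 The renormalised cost

Set $b_s=\kappa+\varepsilon(\xi+Z_s)$ and $\bar b_s=b_{\lfloor s\rfloor}$, and define
$$F_1=\tfrac32(b^2-1-\varepsilon^2c_M)W,\quad F_2=\tfrac32\varepsilon bW^{:2:},\quad\bar F_2=\tfrac32\varepsilon\bar bW^{:2:},\quad F_3=\tfrac12\varepsilon^2W^{:3:}.$$
The *renormalised drift* is
$$h=u+q^*(\bar F_2+F_3).\tag{3.1}$$
We measure the size of a control by
$$\mathcal E=\int_0^J\|h_s\|_2^2\,ds,\qquad\mathcal D=1+\mathcal E+M^{-1}\|\xi\|_2^2+\varepsilon^2\|\xi\|_4^4.$$

**Theorem 3.2.** *There is a constant $e_0=e_0(\varepsilon,a)$ such that every tame control satisfies*
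$$\mathcal J=\operatorname{Ent}(\psi|\mu)+\mathbb E\int\Big[P(\xi)+\frac12\int_0^J|h_s|^2ds+\mathfrak e\Big]+e_0L^3,$$
$$\|\mathfrak e\|_1\lesssim M^{-1/8}\mathcal D,\qquad\|Z_J\|_2^2\lesssim M^{-2}\mathcal D.$$
*The variable $\mathfrak e(x)$ is a function of $(\kappa,\xi,\beta,h)$ within distance $1$ of $x$. This function is the same for both boundary conditions.*

We first invert (3.1).

**Lemma 3.3.** *Let $\psi,\beta$ be as in Section 2.2, with the first bound in (2.4). Let $h$ be progressively measurable and square integrable, and suppose that $qh$ obeys the bound on $\dot Z$ in (2.4). Then (3.1) defines a tame control. Moreover, for any control, $Z_s(x)$ depends only on $(\kappa,\xi,\beta,h)$ within distance $O(1/M)$ of $x$.*

*Proof.* On $[j,j+1)$, the force $\bar F_2$ involves $Z$ only through $Z_j$. So (3.1) determines $u$ recursively, and the ranges add up to $O(\sum_j1/t_j)$.

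We use the maximum norm. Let $p_j=p(1+\frac1{j+1})$. Hölder's inequality, with an exponent $O((j+1)^2)$ on $W^{:2:}$, gives
$$\|b_{j+1}\|_{p_{j+1}}\le\big(1+C\varepsilon^2(j+1)^2/t_j\big)\|b_j\|_{p_j}+CM^{1/10}t_j^{1/2}.$$
Hence $\|b_j\|_p\lesssim M^2t_j^{1/2}$ for every $p$. Inserting this into (3.1) gives (2.4). ∎

*Proof of Theorem 3.2.* Set $Y_s=\int_0^s\Gamma F_3$, $N=Z+Y$ and $\tilde b=b+\varepsilon Y$.

**— The identity.** We have $P_{c_1}(y+W_J)=\sum_iP^{(i)}(y)W_J^{:i:}/i!$, and the Wick powers are martingales started at zero. Therefore
$$\mathbb EP_{c_1}(\eta)=\mathbb EP(\xi+Z_J)+\mathbb E\int_0^J\dot Z\,(F_1+F_2+F_3)\,ds.$$
Completing the square yields
$$\begin{aligned}\tfrac12\|u\|_{L^2}^2+\langle\dot Z,F_1+F_2+F_3\rangle={}&\tfrac12\|h\|_{L^2}^2+\langle\dot N,F_1+F_2-\bar F_2\rangle\\&-\tfrac12\langle\bar F_2,\Gamma\bar F_2\rangle-\langle F_1+F_2+\tfrac12F_3,\Gamma F_3\rangle.\end{aligned}$$

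For the counterterm, let $c_2(s)=c_2-\int G_J^3+\int G_s^3$, so that $\dot c_2=3\gamma$. We have $|\mathsf C-G_J|\le c_M$, and $\mathsf C$ and $G_J$ are bounded in $L^2$. Thus $|c_2(s)|\lesssim M+s$. Chaos orthogonality gives $\mathbb E[W\dot Y]=0$, so
$$c_2\,\mathbb E[b_J^2+2\varepsilon b_JW_J]=c_2(0)\,\mathbb Eb_0^2+\mathbb E\int_0^J\Big[3\gamma(b^2+2\varepsilon bW)+2\varepsilon c_2(s)(b\dot Z+\varepsilon W\dot N)\Big]ds.$$

Write $f\diamond\Xi=f\,(\varrho*\Xi)+(f-\varrho*f)\,\Xi$, which has the same spatial integral as $f\Xi$. Combining the three identities and using $\mathbb E\Xi_1=0$, we obtain the formula for $\mathcal J$ with
$$e_0=\tfrac34\varepsilon^4c_2G_J(0)+\int_0^J\mathbb E\big[\tfrac34\varepsilon^4Y\Xi_3-\tfrac12F_3\Gamma F_3\big]ds$$
and $\mathfrak e=\mathfrak e_1+\dots+\mathfrak e_5$, where
$$\begin{aligned}
\mathfrak e_1&=P(\xi+Z_J)-P(\xi),\\
\mathfrak e_2&=\int_0^J\dot N(F_1+F_2-\bar F_2)\,ds,\\
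\mathfrak e_3&=\tfrac34\varepsilon^2c_2(0)b_0^2+\tfrac32\varepsilon^3\int_0^Jc_2(s)(b\dot Z+\varepsilon W\dot N)\,ds,\\
\mathfrak e_4&=\tfrac98\varepsilon^2\int_0^J\Big[2\gamma(b^2-\bar b^2)-\bar bW^{:2:}\big(\Gamma(\bar bW^{:2:})-\bar b\,\Gamma W^{:2:}\big)\Big]ds,\\
\mathfrak e_5&=-\int_0^J\Big[\tfrac34\varepsilon^2\,b^2\diamond\Xi_1+\tfrac98\varepsilon^2\,\bar b^2\diamond\Xi_2+\tfrac34\varepsilon^3\,\tilde b\diamond\Xi_3\Big]ds.
\end{aligned}$$
Because all kernels have finite range, $e_0$ depends neither on $L$ nor on the boundary condition. Locality of $\mathfrak e$ follows from Lemma 3.3.

**— Bounds on the drift.** We have $\|\dot Y\|_p\lesssim\varepsilon^2t^{-1/2}$ and $\|\nabla\dot Y\|_p\lesssim\varepsilon^2t^{1/2}$. Set
$$\mathcal N^2=1+\max_j\int_j^{j+1}\|h-q^*\bar F_2\|_2^2\,ds<\infty.$$
Since $\dot N=q(h-q^*\bar F_2)$,
$$\int_j^{j+1}\big(t\|\dot N\|_2+\|\nabla\dot N\|_2\big)ds\lesssim\mathcal N.\tag{3.2}$$
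We interpolate this with (2.4). For $p>2$ and $0<\vartheta<2/p$, we get
$$\int_j^{j+1}\|\varepsilon\dot N\|_p\,ds\lesssim M^{1/10}(\varepsilon\mathcal N)^\vartheta\,t^{(1-3\vartheta)/2}.\tag{3.3}$$

The choice $(p,\vartheta)=(5,\frac38)$ gives $\int_j^{j+1}\|\dot b\|_5\lesssim t^{-1/16}\mathcal N^{1/2}$. The same interpolation gives $\|\varepsilon\xi\|_5\lesssim\mathcal D^{1/4}$. Since $\|q^*\bar F_2\|_2\lesssim\varepsilon\|\bar b\|_5$, it follows that $\mathcal N\lesssim\mathcal D^{1/2}+\varepsilon\mathcal N^{1/2}$. Hence
$$\mathcal N^2\lesssim\mathcal D,\qquad\|b\|_5\lesssim\mathcal D^{1/4},\qquad\|b-\bar b\|_5\lesssim t^{-1/16}\mathcal D^{1/4},\qquad\|Z_J\|_2\lesssim M^{-1}\mathcal D^{1/2}.\tag{3.4}$$
The choice $(p,\vartheta)=(4,\frac12-10^{-4})$, together with $\varepsilon\asymp M^{-100}$, gives
$$\varepsilon^2\|Z_J\|_4^4\lesssim\varepsilon^{4\vartheta-2}M^{12/5-6\vartheta}\,\mathcal D\lesssim M^{-1/2}\mathcal D.\tag{3.5}$$
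Finally, (3.2) and $\sum_jt_j^{-1/2}\min(1,|y|t_j)\lesssim|y|^{1/2}$ give, for $|y|\le1$,
$$\|\nabla\tilde b\|_2+|y|^{-1/2}\|b(\cdot+y)-b\|_2\lesssim M^2(1+s)\mathcal D^{1/2}.\tag{3.6}$$

**— Bounds on the errors.** Since $|P'(y)|\lesssim1+|y|+\varepsilon^2|y|^3$, (3.4) and (3.5) give
$$\|\mathfrak e_1\|_1\lesssim\|Z_J\|_2\big(1+\|\xi\|_2+\|Z_J\|_2\big)+\varepsilon^2\|Z_J\|_4\big(\|\xi\|_4^3+\|Z_J\|_4^3\big)\lesssim M^{-1/8}\mathcal D.$$

By (3.4), $\|F_1\|_2\lesssim t^{1/2}\mathcal D^{1/2}$ and $\|F_2-\bar F_2\|_2\lesssim\varepsilon t^{15/16}\mathcal D^{1/4}$. With (3.2) we get $\|\mathfrak e_2\|_1\lesssim M^{-1/2}\mathcal D$. In the same way, $\|\mathfrak e_3\|_1\lesssim\varepsilon^2M\mathcal D$.

In $\mathfrak e_4$, the first term has a factor $b-\bar b$. The second has a factor $\bar b(\cdot+y)-\bar b$ with $|y|\lesssim1/t$, and $\|\Gamma\|_{L^1}\|W^{:2:}\|_8^2\lesssim1$. These factors are estimated by (3.4) and (3.6).

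For $\mathfrak e_5$, Lemma 3.1 gives
$$\|b^2\diamond\Xi_1\|_1\lesssim t^{-1/20}\|b\|_4^2+\|b\|_4\max_{|y|\lesssim t^{-3/5}}\|b(\cdot+y)-b\|_2,$$
$$\|\tilde b\diamond\Xi_3\|_1\lesssim t^{-1/20}\|\tilde b\|_2+t^{1/2-3/5}\|\nabla\tilde b\|_2,$$
and the term with $\Xi_2$ is treated like the one with $\Xi_1$. Therefore
$$\|\mathfrak e_4\|_1+\|\mathfrak e_5\|_1\lesssim\varepsilon^2M^2\mathcal D\int_0^J(1+s)\,t^{-1/20}ds\lesssim\varepsilon\mathcal D.\qquad∎$$

### 3.3 Probabilities of tame events

We now use mean norms. Define
$$Q(\xi)=\frac12\int v\,(\xi^2-c_M),\qquad r(y)=\frac{\varepsilon\kappa}2y^3+\frac{\varepsilon^2}8y^4.$$
Consider the optimal control for a tame event $E$, and let $\mathcal H=L^{-3}\operatorname{Ent}(\psi|\mu)$. By (B5) and $0\le\hat R\le1$, we can write $\xi=\xi_0+\zeta$, where $\xi_0$ is centred Gaussian with covariance $R^2A^{-1}$ and
$$\mathcal H':=\mathcal H-L^{-3}\,\mathbb E\mathcal A(\zeta)\ge0.$$
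Set $\mathcal D'=1+\mathcal E+\mathcal H+\varepsilon^2\overline{\mathbb E}\zeta^4$, and note that $\mathcal D\lesssim\mathcal D'$.

**Corollary 3.4.** *For every tame event $E$ and every periodic background $\kappa$,*
$$-\frac{\log\nu(E)}{L^3}\ge\frac{\varepsilon^{-2}S(\kappa)+\mathbb EQ(\xi)}{L^3}+\mathcal H+\frac{\mathcal E}2+\overline{\mathbb E}r(\zeta)-CM^{-1/8}\mathcal D'.$$

*Proof.* First take $\kappa=1$, $\psi\sim\mu$ and $h=0$. By (2.2), Lemma 3.3 and Theorem 3.2,
$$-\log\int e^{-\mathcal V}d\mu\le(e_0+CM^{-1/8})L^3.$$
This bounds $\mathcal Z^+$ from below. For the integral over $E$, we use (2.1), (2.3) and Theorem 3.2 with the given $\kappa$. It remains to replace $P$. With $T=M^{1/2}+|\xi_0|$,
$$\big|P(\xi)-\tfrac v2(\xi^2-c_M)-r(\zeta)\big|\lesssim\varepsilon T(T^2+\zeta^2)+\varepsilon^2T(T^3+|\zeta|^3).$$
By Hölder's inequality, the mean of the right side is $O(\varepsilon^{1/2}M^2\mathcal D')$. ∎

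For $\kappa=1$ we have $Q=0$ and
$$\mathcal H+\overline{\mathbb E}r(\zeta)=\mathcal H'+\varepsilon^{-2}L^{-3}\,\mathbb ES(1+\varepsilon\zeta).\tag{3.7}$$

**Proposition 3.5.** *For a suitable $C$, the event $E=\{|\mathfrak m-1|\le C\varepsilon M^{1/2}\}$ is tame and $\nu(E)\ge\frac18$. Its optimal control for $\kappa=1$ satisfies $\mathcal D\lesssim1$ and, for all $f$,*
$$\|\langle\psi,f\rangle\|_{L^p(\mathbb P)}\lesssim\|f\|_{H^{-1}}+M^{1/2}\|f\|_{L^1}.\tag{3.8}$$

*Proof.* First let $E=\{\mathfrak m\in I\}$ for any interval $I\subset[0,7]$ with $\nu(E)\ge\frac18$. In three dimensions, $L^{-3}\sum_{0<|\mathbf p|\le1}|\mathbf p|^{-2}\lesssim1$. Hence (B2) gives
$$\|\langle\phi-\mathfrak m,g\rangle\|_{L^p(\nu(\cdot|E))}\lesssim\varepsilon\Big(\|g\|_{H^{-1}}+\max_{|\mathbf p|\le1}|\hat g(\mathbf p)|\Big).\tag{3.9}$$
If $g$ is supported in a ball of radius $2$, the maximum is $O(\|g\|_{H^{-1}})$. So $E$ is tame. By (2.6) and (3.9),
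$$\|\varepsilon\xi-\hat R(0)^2(\mathfrak m-1)\|_p\lesssim\varepsilon M^{1/2}.\tag{3.10}$$
In particular, $\mathbb P(\varepsilon\zeta(x)<-\frac32)\le\varepsilon^2$. Moreover,
$$U(1+y)\ge c(y^2+y^4)-C\mathbf 1_{y<-3/2}.$$
Corollary 3.4 and (3.7) therefore give $\mathcal D'\lesssim1$. By (3.10) again,
$$\mathbb E(\mathfrak m-1)^2\lesssim\varepsilon^2M.\tag{3.11}$$

We now show that $I=[0,7]$ is admissible. Suppose that $\nu(\mathfrak m^2)\le4$. By symmetry, $\nu(0\le\mathfrak m\le7)\ge\frac14$, and (B3) gives $\nu(\mathfrak m^4)\le48$. With (3.11), we get
$$\nu(\mathfrak m^2)\le2+\tfrac{48}{49}<3.$$
This implication holds for all small $\varepsilon$, uniformly in $a$ and $L$. For fixed $a$ and $L$, the quantity $\nu(\mathfrak m^2)$ is continuous in $\varepsilon$. It tends to $1$ as $\varepsilon\to0$, by Laplace's method in finite dimensions. Hence it stays below $3$.

Chebyshev's inequality and (3.11) now give $\nu(E)\ge\frac18$ for the event in the statement. The first part of the proof applies to this event, and (3.8) follows from (2.6) and (3.9) with $g=Rf$. ∎

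## 4 The determinant of the Hessian

From now on, $L\ge1/\varepsilon$ and $a\le a_0(\varepsilon)$. Fix a smooth odd function $\tilde k$ with values in $[-1,1]$ that equals $k$ on $[0,\ell-1]$, equals $1$ on $[\ell,\infty)$, and satisfies $\|\tilde k-k\|_{C^4}\lesssim e^{-\ell}$.

Let $y_1,\dots,y_n$ be at mutual distance at least $4\ell$ modulo $L$, and let $\Sigma=\bigcup_i\{|x_1-y_i|\le\ell\}$. A field $\kappa$ has *$n$ walls* if it equals $\pm\tilde k(x_1-y_i)$ for $|x_1-y_i|\le2\ell$ and is locally constant off $\Sigma$. For small $a_0$, such a field is a background and
$$S(\kappa)=nL^2\big(\tfrac23+O(\varepsilon^3)\big).\tag{4.1}$$

**Proposition 4.1.** *Let $\kappa$ have $n$ walls. Let $\xi$ be a centred Gaussian field on $\Sigma$ whose covariance $\mathsf G$ satisfies, on $L^2(\Sigma)$ and with the periodic $A^{-1}$,*
$$\|\mathsf G-A^{-1}\|\lesssim M^{-2},\qquad\|\mathsf G-A^{-1}\|_{\rm HS}^2\lesssim|\Sigma|/M,\qquad|\mathsf G(x,x)-c_M|\lesssim1/M.$$
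*Then the spectrum of $1+\lambda v\mathsf G$ lies in $[\frac12\ell^{-8},\infty)$, and*
$$-\log\mathbb Ee^{-\lambda Q(\xi)}=nL^2\big(\tau_1+O(1/\ell)\big).$$
*The hypotheses hold for $\mathsf G=R^2A^{-1}$.*

*Proof.* The last claim follows from $A^{-1}-R^2A^{-1}=G_J$ and (B7). The zeroth chaos component of $Q$ is $\mathbb EQ=O(nL^2/M)$. By (B6), it remains to evaluate $\det_2(1+\lambda T)$ for $T=v\mathsf G$.

**— Decoupling the walls.** Let $T_0$ be the direct sum of $n$ copies of the continuum operator $V(1-\Delta)^{-1}$ on $L^2(\mathbb R\times(\mathbb R/L\mathbb Z)^2)$. Then $\|T_0\|_{\rm HS}^2\lesssim nL^2$. We regard lattice functions as piecewise constant and extend $T$ by zero, so that both operators act on the same space.

By (B7), replacing $A^{-1}$ by its continuum version costs $o(1)$ in norm and $o(|\Sigma|^{1/2})$ in Hilbert–Schmidt norm as $a\to0$, uniformly in $L$. The remaining difference from $T_0$ has two parts. One comes from distinct walls or periodic images, which are at least $2\ell$ apart. The other comes from pairs of points near a single wall, one of which is at distance at least $\ell-1$ from it. Both are exponentially small in $\ell$, by the decay of $V$ and of the Green's function. Thus
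$$\|T-T_0\|\lesssim M^{-2},\qquad\|T-T_0\|_{\rm HS}^2\lesssim nL^2\ell/M.$$

The operator $1-\partial_1^2+V$ annihilates $k'>0$, so it is nonnegative. For $0\le z<1$, the identity $(1+zT_0)^{-1}=1-zV(1-\Delta+zV)^{-1}$ then gives
$$\|(1+zT_0)^{-1}\|\lesssim(1-z)^{-1}.$$
For $z\le1-\frac12\ell^{-8}$, this bound persists along the segment from $T_0$ to $T$. The spectrum of $T$ is real, so the spectral claim follows. The formula
$$d\log\det{}_2(1+T)=-\operatorname{Tr}\big[(1+T)^{-1}T\,dT\big]\tag{4.2}$$
shows that replacing $T$ by $T_0$ changes the logarithm of the determinant by $O(nL^2\ell^{9}M^{-1/2})$.

**— The transverse momenta.** Let $\omega^2=1+|\mathbf p|^2$ and $D_z(\mathbf p)=\log\det_2(1+zV(\omega^2-\partial_1^2)^{-1})$. Then
$$\log\det{}_2(1+\lambda T_0)=n\sum_{\mathbf p\in(2\pi/L)\mathbb Z^2}D_\lambda(\mathbf p).$$
We have $\|V(\omega^2-\partial_1^2)^{-1}\|_{\rm HS}^2\lesssim\omega^{-3}$ and $\omega^2-\partial_1^2+zV\ge1-z+|\mathbf p|^2$. So (4.2) gives
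$$|\partial_zD_z|+|\nabla_{\mathbf p}D_z|\lesssim\omega^{-3}\big(1+(1-z+|\mathbf p|^2)^{-1}\big).$$
Per unit area, passing from the sum to the integral therefore costs $O(\ell^8/L)$, and passing from $\lambda$ to $1$ costs $O(\ell^{-7})$. This yields the integral in (1.1).

**— Evaluation.** The function $e^{-\omega x_1}(3k^2+6\omega k+4\omega^2-1)$ is annihilated by $\omega^2-\partial_1^2+V$. By the Jost–Pais formula [Sim05, Ch. 5], the Fredholm determinant is the ratio of the limits of the bracket at $-\infty$ and $+\infty$. The trace is $(2\omega)^{-1}\int V=-3/\omega$. Hence
$$D_1=\sum_{\sigma\in\{1/2,\,1\}}\Big[\log\frac{\omega-\sigma}{\omega+\sigma}+\frac{2\sigma}\omega\Big],\qquad\tau_1=\frac1{4\pi}\int_1^\infty D_1\,\omega\,d\omega.$$
Differentiating in $\sigma$ shows that each summand contributes $-\int_0^\sigma y\log\frac{1+y}{1-y}\,dy$ to the last integral. The two values are $-\frac12+\frac38\log3$ and $-1$, which proves the second equality in (1.1). ∎

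## 5 The upper bound

We insert a wall into the optimal periodic control. Since Theorem 3.2 is local, the bulk contributions cancel exactly.

**Proposition 5.1.** *We have $\tau_{a,L}\le\tau_*+C/\ell$.*

*Proof.* Let $(\psi,\beta,u)$ be the control from Proposition 3.5, with renormalised drift $h$. Its law is translation invariant, so $\mathcal D\lesssim1$ also in the maximum norm, which we use in this proof. Let $\kappa\in\Omega^-$ have one wall at $0$ and equal $1$ for $\ell\le x_1\le L-\ell$.

**— The large scales.** Let $O=\{|x_1|<3\ell\}$. Let $\bar\psi$ agree with $\psi$ off $O$ and solve $A\bar\psi=0$ in $O$. Under $\mu^+$, the field $\psi-\bar\psi$ is independent of $\bar\psi$ and has the Dirichlet law $\mu^D$.

The Poisson kernel of $O$ is positive with mass at most $1$. Solving the equation for each transverse momentum shows that, for $|x_1|\le2\ell$, its Fourier transform is $O(e^{-c\omega\ell})$. In this region, the $\mu^+$-covariance of $\bar\psi$ therefore has norm and diagonal $O(e^{-c\ell})$. This has two consequences. By (3.8),
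$$\|\bar\psi(x)\|_{L^p(\mathbb P)}\lesssim e^{-c\ell}\qquad\text{for }|x_1|\le2\ell.\tag{5.1}$$
Also, Proposition 4.1 applies to the image of $\mu^D$ under $R$.

Let $\psi'$ be independent of everything else, with law proportional to $e^{-\lambda Q(R\psi')}\mu^D$, and extend it antiperiodically. Let $\chi(x_1)$ be antiperiodic and $1$-Lipschitz, vanish for $|x_1|\le\ell+1$, and equal $1$ on $[\ell+2,L-\ell-2]$. Set
$$\psi^-=\chi\bar\psi+\psi'\in\Omega^-,\qquad\xi^-=R\psi^-.$$
By Proposition 4.1, the covariance of $\psi'$ is at most $2\ell^8$ times that of $\mu^D$. The functional $R\bar\psi(x)$ has $\mu^+$-variance $O(M)$ and a kernel of $L^1$ norm $O(1)$. For its gradient, these bounds are $O(M^3)$ and $O(M)$. So (3.8) and (5.1) give
$$\|\xi\|_p+\|\xi^-\|_p+M^{-1}\|\nabla\xi^-\|_p\lesssim\ell^4M^{1/2}.\tag{5.2}$$

Let $\mathcal G(\psi)=\operatorname{Ent}(\psi|\mu^\pm)-\log\int_{\Omega^\pm}e^{-\mathcal A}$. This equals $\mathbb E\mathcal A(\psi)$ minus the differential entropy of $\psi$. The fields $\psi$ and $\psi^-$ agree for $3\ell\le x_1\le L-3\ell$. We apply the chain rule for entropy and discard the nonnegative conditional relative entropy of $\psi$ in $O$. This gives
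$$\mathcal G(\psi^-)-\mathcal G(\psi)\le\operatorname{Ent}(\psi'|\mu^D)+\mathbb E[\mathcal A(\chi\bar\psi)-\mathcal A(\bar\psi)].$$
Since $A\bar\psi=0$ wherever $\chi^2\neq1$, the last bracket equals $\frac12\int(\nabla_1\chi)^2\,\bar\psi\,\bar\psi(\cdot+ae_1)$. By (5.1), its mean is $O(e^{-c\ell}L^2)$.

Next, $Q(\xi^-)=Q(R\psi')$. Tilting by $e^{-\lambda Q}$ lowers the mean of $Q$, so $\mathbb EQ(\xi^-)\le CL^2/M$. Proposition 4.1 gives
$$\operatorname{Ent}(\psi'|\mu^D)+\mathbb EQ(\xi^-)=-\log\mathbb E_{\mu^D}e^{-\lambda Q}+(1-\lambda)\,\mathbb EQ(\xi^-)\le L^2(\tau_1+C/\ell).$$

**— The small scales.** Let $\beta^-$ and $h^-$ be the antiperiodic extensions of $\beta|_\Lambda$ and $h|_\Lambda$. Then $qh^-(x)=\langle h,f\rangle$, where $f$ is the kernel of $q$ up to signs. By (2.5) and (3.1), Lemma 3.3 applies. It yields a tame antiperiodic control, for which $\mathcal D\lesssim\ell^8$ by (5.2).

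Apply Theorem 3.2 to both controls. The terms containing $|h|^2$ and $e_0$ coincide. So do $P(\xi)$ and $\mathfrak e$ for $3\ell+2\le x_1\le L-3\ell-2$. The remaining region has volume $O(\ell L^2)$. On it, both errors $\mathfrak e$ have mean $O(\ell^8M^{-1/8})$, and the terms of $P$ other than $Q$ have mean $O(\varepsilon\ell^{12}M^{3/2})$.

Combining these estimates with (2.1)–(2.3) and (4.1), we obtain
$$-\log\mathcal Z^-+\log\big(\mathcal Z^+\nu(E)\big)\le L^2(\tau_*+C/\ell).$$
Since $\nu(E)\ge\frac18$, the claim follows. ∎

## 6 The lower bound

Here we cut the interface into pieces of area $\ell^2$ and estimate each piece in a frame adapted to its position.

### 6.1 A twisted chessboard estimate

Tile the $(x_2,x_3)$-torus by $n_\perp=(L/\ell)^2$ closed squares $\square$ of side $\ell$. A *tube* is a set $\mathbb R\times\square$. A *block* is a set $[i,i+m]\times\square$ with $i\in\mathbb Z$ and $m\le L/2$ a power of two. A *plate* is a block with $m=1$. Sums over closed boxes carry trapezoidal weights, so they are additive and covariant under reflections.

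For an event $E$ in a block $B$, let $E^*\subset\Omega^+$ be the intersection of its images under repeated reflection in the faces of $B$. Set
$$\mathfrak z(E)=\nu(E^*)^{|B|/L^3}.$$
We write $\mathcal Z^\pm(E)$ for the partition function restricted to $E$.

**Lemma 6.1.** *Tile one period of each tube by congruent blocks, where the tiling may depend on the tube. For any events $E_B$ in these blocks,*
$$\mathcal Z^-\Big(\bigcap_BE_B\Big)\le\mathcal Z^+\prod_B\mathfrak z(E_B).$$

*Proof.* The antiperiodic measure is reflection positive in $x_2$ and $x_3$. By (B1), the left side is at most the geometric mean of $n_\perp$ terms. In each term, the events of one tube have been reflected into all tubes.

Consider one such term, with $n$ blocks per period, and note that $n$ is even. Integrating out the interior of each of the $n$ slabs gives Hilbert–Schmidt transfer operators $T_1,\dots,T_n$. The term equals $\operatorname{Tr}(T_1\cdots T_n\mathsf S)$, where $\mathsf S$ is the unitary induced by $\phi\mapsto-\phi$. By Hölder's inequality for Schatten norms, it is at most
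$$\prod_i\Big(\operatorname{Tr}\big[(T_iT_i^*)^{n/2}\big]\Big)^{1/n}.$$
The adjoint corresponds to reflection in $x_1$, so these traces are the quantities $\mathcal Z^+(E_B^*)$. ∎

### 6.2 The cost of a piece of interface

A *plaquette* is a face of a cube of the grid $\delta\mathbb Z^3$. The *test averages* of a field are its averages over plaquettes and over cubes of the grid $\rho\mathbb Z^3$. A plate has *sign* $\pm$ if all plaquette averages of $\pm\phi$ in it are at least $1-\delta$. Plates that share a face cannot have opposite signs. We use three types of event.

- **Bad.** The block is a plate, and it has no sign.
- **Rough.** The block is $B=[i-2w,i+2w]\times\square$. Two plates in $[i-w,i+w]\times\square$ have opposite signs. Moreover, there are no $y_0\in[i-w,i+w]$ and no sign for which all $\rho$-cube averages of $\phi\mp k(x_1-y_0)$ in $B$ have modulus at most $\rho^2$.
- **Flat**, with parameters $i\in\mathbb Z$, $y\in\varepsilon^2\mathbb Z\cap[i-1,i+1]$ and a sign. The block is $B=[i-\frac{\ell^2}2,i+\frac{\ell^2}2]\times\square$. All $\rho$-cube averages of $\phi\mp\tilde k(x_1-y)$ in $B$ have modulus at most $\rho$. The integral of this field over $B'=[i-1,i+1]\times\square$ has modulus at most $\varepsilon$.

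**Lemma 6.2.** *If $E$ is of one of these types and $\mathfrak z(E)\ge e^{-\ell^3/\varepsilon^2}$, then $E^*$ is tame.*

*Proof.* The measure $\pi=\nu(\cdot|E^*)$ is reflection positive in the faces of the blocks. Let $\Phi$ be linear with $|\Phi(\phi)|\le\|\nabla\phi\|_{L^2(B)}$. The sum of its reflected copies has the form $\langle\nabla\phi,f\rangle$ with $\|f\|_{L^2}^2\le L^3/|B|$. By (B1) for $\pi$ and (B2) for $\nu$,
$$\pi(e^{\pm\Phi/\varepsilon^2})\le\mathfrak z(E)^{-1}\,\nu\big(e^{\pm\langle\nabla\phi,f\rangle/\varepsilon^2}\big)^{|B|/L^3}\le e^{(\ell^3+1)/\varepsilon^2}.$$
Thus $\|\Phi\|_{L^p(\pi)}\lesssim\ell^3$.

There are $\ell^{O(1)}$ test averages in $B$. By the Poincaré and trace inequalities, each differs from the average over $B$ by $\ell^{O(1)}$ times such a functional. On $E$, some test average is at most $2$ and some is at least $-2$. So the average over $B$ has $L^p(\pi)$ norm $\lesssim\ell^{O(1)}$. The same then holds for every linear functional bounded by $\|\phi\|_{H^1(B)}$.

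Finally, let $g$ be supported in a ball of radius $2$. Then $\langle\phi,g\rangle/\|g\|_{H^{-1}}$ is bounded by a constant times the $H^1$ norm of $\phi$ on boundedly many blocks. By the Riesz representation theorem, it splits into functionals of the preceding kind. Taking $K$ large completes the proof. ∎

**Proposition 6.3.** *Bad events satisfy $\mathfrak z\le e^{-c\delta^4/\varepsilon^2}$. Rough and flat events satisfy $\mathfrak z\le e^{-\ell^2(\tau_*-C/\ell)}$.*

*Proof.* By Lemma 6.2, we may assume that $E^*$ is tame. We use its optimal control. The density $f$ of a test average satisfies $\langle f,G_Jf\rangle\lesssim1/(M\delta^2)$. By (2.5), the test averages of
$$\phi-\kappa-\varepsilon\zeta=\varepsilon(\eta-\xi+\xi_0)$$
are $O(M^{-1/3})$ in every $L^p(\mathbb P)$. Hence, in each block,
$$\text{with probability at least }1-\varepsilon^3,\text{ they all have modulus at most }M^{-1/4}.\tag{6.1}$$

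**— Bad and rough events.** Take $\kappa=1$. Let $\mathfrak s=c\delta^4$ in the bad case and $\mathfrak s=(\frac23+\delta^2)\ell^2$ in the rough case. By Lemma A.1, the field $1+\varepsilon\zeta$ has energy at least $\mathfrak s$ in every block in which the event in (6.1) occurs. Furthermore,
$$\mathcal D'\lesssim\mathcal E+\mathcal H'+\varepsilon^{-2}\big(1+L^{-3}\,\mathbb ES(1+\varepsilon\zeta)\big).$$
Corollary 3.4 and (3.7) give
$$-\varepsilon^2\log\mathfrak z\ge\mathfrak s-CM^{-1/8}(\mathfrak s+|B|).$$
This suffices for large $K$.

**— Flat events.** Let $\kappa$ extend $\pm\tilde k(x_1-y)$ from $B$ by reflection. It has $L/\ell^2$ walls. Write $\bar Q=L^{-3}\mathbb EQ(\xi)$. Let $\theta=\ell^{-5}$, and define $\lambda'=1+O(\ell^{-3})$ by $(1-\theta)\lambda+\theta\lambda'=1$. Then
$$\mathcal H+\bar Q=(1-\theta)(\mathcal H+\lambda\bar Q)+\theta(\mathcal H+\lambda'\bar Q).$$
The Gibbs variational principle and Proposition 4.1 give
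$$\mathcal H+\lambda\bar Q\ge\ell^{-2}\tau_1-C\ell^{-3}.\tag{6.2}$$

For the second bracket, we have $\mathbb E\|v\xi_0\|_{H^{-1}}^2\le\operatorname{Tr}[(A^{-1}v)^2]\lesssim L^3$. So
$$\bar Q\ge\tfrac12\overline{\mathbb E}[v\zeta^2]-C(1+\mathcal H^{1/2}).$$
We also have $\zeta=\eta-\xi_0-W_J-Z_J$, and $|\int_{B'}\eta|\le1$ in every block. Hence
$$L^{-3}\,\mathbb E\sum_B\Big(\int_{B'}\zeta\Big)^2\lesssim1+\ell^2\|Z_J\|_2^2\lesssim1+M^{-1}\mathcal D'.$$
Summing Lemma A.2 over the blocks and using Young's inequality, we obtain
$$\mathcal H+\lambda'\bar Q\ge c\ell^{-2}\mathcal H-C\ell^2-CM^{-1}\mathcal D'.\tag{6.3}$$

It remains to bound the cubic term. Let $z=\varepsilon\zeta$, and let $\bar z$ be its average on each $\rho$-cube. Pointwise,
$$\tfrac12\kappa z^3+\tfrac1{16}z^4\ge-\tfrac12|z|^3\mathbf 1_{|z|\le8}\ge-C\big(\rho z^2+|z-\bar z|^2+\mathbf 1_{|\bar z|>2\rho}\big).$$
The Poincaré inequality, the definition of a flat event and (6.1) give
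$$\overline{\mathbb E}r(\zeta)\ge\tfrac1{16}\varepsilon^2\overline{\mathbb E}\zeta^4-C\rho\mathcal H-C\varepsilon.\tag{6.4}$$

Insert (6.2)–(6.4) into Corollary 3.4. The positive terms $c\ell^{-7}\mathcal H$, $\frac12\mathcal E$ and $\frac1{16}\varepsilon^2\overline{\mathbb E}\zeta^4$ absorb all errors up to $O(\ell^{-3})$. Multiplying by $|B|=\ell^4$ and using (4.1) proves the claim. ∎

### 6.3 Summing over interfaces

A *run* is a maximal set of consecutive bad plates in a tube, taken modulo $L$. It is *charged* if it fills the tube or if the two plates adjacent to a lift of it have opposite signs. By antiperiodicity, each tube contains an odd number of charged runs. A *cluster* is a connected component of the union of the closed bad plates in the torus.

**Lemma 6.4.** *For every $\phi\in\Omega^-$, some cluster contains a charged run in every tube.*

*Proof.* It suffices to show that, for each cluster, the parity of its number of charged runs is the same in two tubes that share a face. Let $I\subset\mathbb Z/L\mathbb Z$ be the set of positions at which at least one of the two plates is bad.

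If $I$ is everything, all bad plates of both tubes lie in one cluster, and the claim is clear. Otherwise, consider a maximal interval of $I$. The bad plates over it lie in one cluster. Just beyond either end, both tubes have a sign, and these signs agree. In either tube, the number of charged runs over the interval is odd exactly when the signs at the two ends differ. ∎

We can now complete the argument.

*Proof of Theorem 1.* Take the cluster from Lemma 6.4, and let $m$ be its number of plates.

There are at most $LC^m$ possible clusters of size $m$. By Lemma 6.1 and Proposition 6.3, those with $m\ge wn_\perp$ contribute to $\mathcal Z^-/\mathcal Z^+$ at most
$$\sum_{m\ge wn_\perp}LC^me^{-c\delta^4m/\varepsilon^2}\le Le^{-L^2\tau_*}.$$

Now let $m<wn_\perp$. In each tube, mark the first plate $[i,i+1]\times\square$ of a charged run of the cluster, or any plate if the run fills the tube. List the marks along a traversal of a spanning tree of the cluster, starting in a fixed tube. Measured in plates, the successive displacements have total length at most $2wn_\perp$. The number of possible sets of marks is therefore at most
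$$L\,e^{2n_\perp}\Big(\sum_{x\in\mathbb Z^3}e^{-|x|_\infty/w}\Big)^{n_\perp}\le L(Cw^3)^{n_\perp}.$$

At each mark, one of three things happens:

1. the $w$ plates starting at the mark are bad;
2. the rough event centred at $i$ occurs;
3. a point $y_0$ and a sign exist as in the definition of the rough event.

In the third case, let $i'$ be an integer nearest to $y_0$. The integral of $\pm\phi-\tilde k(x_1-y)$ over $[i'-1,i'+1]\times\square$ is $O(\ell^2\rho^2)$ at $y=y_0$, and its derivative in $y$ is comparable to $\ell^2$. Hence a flat event occurs for some $y=y_0+O(\rho^2)$.

This leaves $O(w\varepsilon^{-2})$ alternatives per tube. By Proposition 6.3 and $w\delta^4=\ell^3$, each has weight at most $e^{-\ell^2(\tau_*-C/\ell)}$. We apply Lemma 6.1 with the trivial event in all other blocks and obtain
$$\frac{\mathcal Z^-}{\mathcal Z^+}\le2L\,(Cw^4\varepsilon^{-2})^{n_\perp}\,e^{-L^2(\tau_*-C/\ell)}.$$
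Since $\log(w/\varepsilon)\lesssim\log\ell$, this gives $\tau_{a,L}\ge\tau_*-C/\ell$. Together with Proposition 5.1, the theorem follows with $\alpha=1/(100K)$. ∎

## A Technical constructions

*Proof of Lemma 2.1.* If $aM\ge1$, take $R=1$ and $J=0$. Otherwise, write $a^2A/16=\sin^2\vartheta$. For dyadic $n$, set
$$\Psi_n=\Big(\frac{\sin n\vartheta}{n\sin\vartheta}\Big)^2=\prod_{m<n,\ m\text{ dyadic}}\cos^2m\vartheta.$$
This is a polynomial in $A$ of degree $n-1$, and $0\le\Psi_n\lesssim(1+n^2a^2A)^{-1}$. We have $\Psi_1=1$ and
$$A^{-1}(\Psi_n^4-\Psi_{2n}^4)=\frac{n^2a^2}{16}\,\Psi_n^5\sum_{i=0}^3\cos^{2i}n\vartheta.$$
Let $\Gamma_j$ be this operator for $n=1/(at_j)$, and let $R=\Psi_{1/(aM)}^2$. The sum telescopes, and the ranges and Fourier bounds follow.

Each of the four summands of $\Gamma_j$ is the square of a polynomial in $A$, possibly multiplied by $\cos^2\vartheta$. With the lattice shifts $\mathsf T_i$,
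$$16\cos^2\vartheta=4-a^2+\sum_{i=1}^3(1+\mathsf T_i)(1+\mathsf T_i)^*.$$
This gives $q_j$ with at most $16$ components. ∎

We prove the next two lemmas in the continuum. For fixed $\varepsilon$, they involve finitely many blocks up to translation. Interpolations of lattice fields with bounded energy are weakly compact in $H^1(B)$. Along a weakly convergent sequence, the energy is lower semicontinuous, while $L^2$ norms and test averages converge. So both lemmas hold on the lattice for $a\le a_0(\varepsilon)$. We write $S_B$ for the energy in $B$.

**Lemma A.1.**

1. *If $B$ is a plate and $S_B(f)\le c\delta^4$, then for some sign all plaquette averages of $f\mp1$ have modulus at most $\delta/2$.*
2. *Let $B$ be the block of a rough event, and let $S_B(f)\le(\frac23+\delta^2)\ell^2$. Suppose that all plaquette averages of $\pm f$ are at least $1-2\delta$ in two plates $I_\pm\times\square$. Then, for some sign and some $y_0$ in the convex hull of $I_+\cup I_-$, all $\rho$-cube averages of $f\mp k(x_1-y_0)$ have modulus at most $\rho^2/2$.*

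*Proof.* (1) On a unit cube, the bound $U(y)\ge c(|y|-1)^2$ and the Poincaré inequality give $\min_\pm\|f\mp1\|_{H^1}^2\lesssim S_B(f)$. By the trace inequality, a plaquette average is $O(\delta^{-1})$ times the $H^1$ norm. Adjacent cubes share plaquettes, so their signs agree.

(2) For $x_\perp\in\square$, let $S_1(x_\perp)$ be the one-dimensional energy of $f(\cdot,x_\perp)$, and set
$$e(x_\perp)=\sum_\pm\int_{I_\pm}(1\mp f)_+^2\,dx_1.$$
The Poincaré inequality on $\delta$-cubes gives $\int e\lesssim\delta^2\ell^2$.

Let $\Upsilon(y)=\int_0^y\sqrt{2U}$. The energy $S_1$ dominates the total variation of $\Upsilon(f(\cdot,x_\perp))$, so $S_1\ge\frac23-Ce$. It follows that $\|\nabla_\perp f\|_{L^2}^2\lesssim\delta^2\ell^2$. It also follows that $e\lesssim\delta^2$ and $S_1\le\frac23+C\delta^2$ on at least half of $\square$. By the Poincaré inequality on $\square$, one of these lines, $g=f(\cdot,x_\perp)$, satisfies $\|f-g\|_{L^2(B)}\lesssim\delta\ell^2$.

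Assume without loss of generality that $I_-$ lies to the left of $I_+$. Choose $x_\pm\in I_\pm$ with $\pm g(x_\pm)\ge1-C\delta$, and a zero $y_0$ of $g$ between them. The bound on the total variation shows that $g$ is within $O(\delta)$ of $-1$ and $1$ at the two ends of the block. It also shows that $\operatorname{sgn}(x_1-y_0)\,g\ge-\frac12$.

Let $g_1=g'-\frac12(1-g^2)$. Completing the square in $S_1$ gives $\|g_1\|_{L^2}\lesssim\delta$. With $k_0=k(\cdot-y_0)$, the difference $g-k_0$ vanishes at $y_0$ and solves
$$(g-k_0)'=-\tfrac12(g+k_0)(g-k_0)+g_1.$$
Outside a bounded neighbourhood of $y_0$, this equation is uniformly contracting in the direction away from $y_0$. So $\sup|g-k_0|\lesssim\delta$. The cube averages in question are therefore $O(\delta\ell^2\rho^{-3/2})=O(\rho^2/\ell)$. ∎

**Lemma A.2.** *In the block of a flat event, every $f$ satisfies*
$$\int_B\big(|\nabla f|^2+(1+v)f^2\big)+\Big(\int_{B'}f\Big)^2\ge c\ell^{-2}\|f\|_{H^1(B)}^2.$$

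*Proof.* Since $v$ is bounded, it suffices to prove the bound with the $L^2$ norm on the right. Take a partition $\chi_1^2+\chi_2^2=1$ in the variable $x_1$, with $|\chi_i'|\lesssim\ell^{-2}$. Let $\chi_1$ equal $1$ on the middle half of the block and vanish at its ends. The localisation error is $O(\ell^{-4})\|f\|_{L^2}^2$.

The bound is clear for $\chi_2f$, since $v$ vanishes on its support. Extend $\chi_1f$ by zero to the tube, and replace $v$ by $V(\cdot-y)$ at a cost $O(e^{-\ell})\|f\|_{L^2}^2$. The operator $1-\partial_1^2+V$ is nonnegative, with the simple isolated zero mode $k'>0$. The term with $B'$ therefore gives a gap of order one on functions of $x_1$ alone. On their orthogonal complement, the transverse gradient gives the gap $\pi^2/\ell^2$. ∎

## B Background inequalities

**(B1) Chessboard estimate** [FILS78, Bis09]. Suppose that $n$ congruent boxes tile a torus, with an even number in each subdivided direction. Let $\pi$ be a probability measure that is invariant and reflection positive under the reflections in their faces. If $f_B\ge0$ depends only on the field in $B$, then $\pi(\prod_Bf_B)\le\prod_B\pi(f_B^*)^{1/n}$, where $f_B^*$ is the product of all reflected copies of $f_B$. Reflection invariant nearest neighbour Gibbs measures are reflection positive in planes through sites.

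**(B2) Gaussian domination** [FSS76]. For every field $f$ on the bonds,
$$\nu\big(e^{\langle\nabla\phi,f\rangle/\varepsilon^2}\big)\le e^{\|f\|_{L^2}^2/(2\varepsilon^2)}.$$

**(B3) Lebowitz inequality** [GJ87, §4.3]. We have $\nu(\mathfrak m^4)\le3\,\nu(\mathfrak m^2)^2$.

**(B4) Föllmer's formula** [Leh13]. If $\beta$ is a Brownian motion and $u$ is adapted, the law of $\beta+\int u$ has entropy at most $\frac12\mathbb E\int|u|^2$ relative to Wiener measure. Every law of finite relative entropy has such a representation in its own filtration, with equality. We apply this conditionally on $\psi$.

**(B5) Talagrand's inequality** [Tal96]. Every random $\psi$ can be coupled with some $\psi_0\sim\mu$ so that $\mathbb E\mathcal A(\psi-\psi_0)\le\operatorname{Ent}(\psi|\mu)$.

**(B6) Second chaos** [Jan97, Thm. 6.2]. If $\xi$ is centred Gaussian with covariance $\mathsf G$ and $1+\lambda v\mathsf G$ has positive spectrum, then
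$$\mathbb Ee^{-\lambda Q(\xi)}=e^{-\lambda\mathbb EQ(\xi)}\det{}_2(1+\lambda v\mathsf G)^{-1/2}.$$

**(B7) Lattice Green's function.** We use the standard bound $0\le\mathsf C(x)\lesssim e^{-c|x|}/(a+|x|)$. As $a\to0$, $\mathsf C$ converges to $e^{-|x|}/(4\pi|x|)$, locally uniformly away from $0$.
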